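# Growth of Eigenfunctions and Transfer Matrices on the Absolutely Continuous Spectrum of One-dimensional Schrödinger Operators

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Our main subject is the discrete Schrödinger operator
$$(hu)(n)=u(n+1)+u(n-1)+V(n)u(n) \tag{1.1D}$$
on $\ell^2(\{1,2,\dots\})$ with $u(0)=0$. Most of our arguments also cover the Jacobi matrix
$$(hu)(n)=a_nu(n+1)+a_{n-1}u(n-1)+V(n)u(n),\qquad a_n>0,\quad a_0=1, \tag{1.1J}$$
and the continuum operator
$$(Hu)(x)=-u''(x)+V(x)u(x) \tag{1.1C}$$
on $L^2(0,\infty)$, with $u(0)=0$ and $V\in L^1_{\rm loc}[0,\infty)$. All operators are assumed to be limit point at infinity.

Let $u=u_z$ and $v=v_z$ be the solutions at energy $z$ with $u(0)=v(1)=0$, $u(1)=-v(0)=1$. In the continuum, take $u(0)=v'(0)=0$, $u'(0)=v(0)=1$. The Weyl function $m$ is defined on $\mathbb C_+$ by requiring $\psi=v+m(z)u$ to be square summable. The a.c. part of the spectral measure $\rho$ has density $w(E)=\pi^{-1}\operatorname{Im}m(E+i0)$ and essential support $\Sigma_{\rm ac}=\{E\mid 0<w(E)<\infty\}$. We write $\|f\|_L^2$ for $\sum_{n=1}^L|f(n)|^2$ or $\int_0^L|f|^2$, and put
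$$K_L(z)=\|u_z\|_L^2,\qquad N_L(z)=\|u_z\|_L^2+\|v_z\|_L^2 .$$
The transfer matrix from $n'$ to $n$ is $T_E(n,n')$, and $T_E(n)=T_E(n,0)$.

Last and Simon [10, Theorem 1.1] proved that, up to Lebesgue null sets,
$$\Sigma_{\rm ac}=\Bigl\{E\Bigm|\liminf_{L\to\infty}\frac1L\sum_{n=1}^L\|T_E(n)\|^2<\infty\Bigr\}. \tag{1.2}$$
The lower limit comes from Fatou's lemma. For the whole sequence of averages they obtained the bound $C_E(\log L)^{1+\delta}$ [10, Theorem 3.10]. We will show that the averages are bounded, decide when they converge and to what, and find the optimal growth bound for the individual terms. In the continuum we sometimes need the condition
$$\sup_x\int_x^{x+1}\max(-V,0)<\infty, \tag{1.3}$$
which also appears in [10].

**Theorem 1.1.** *Let $h$ be given by (1.1D), with any $V$. For a.e. $E\in\Sigma_{\rm ac}$,*
$$\sup_{L\ge1}\frac1L\sum_{n=1}^L\|T_E(n)\|^2<\infty .$$
*The same holds for (1.1C) under (1.3), with an integral in place of the sum.*

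So for a.e. real $E$, the averages either stay bounded or tend to infinity.

To describe their limit points, let $\nu_L$ be $L^{-1}$ times the eigenvalue counting measure of the Dirichlet restriction to $\{1,\dots,L\}$ or $[0,L]$. The *density of states exists* if $\nu_L$ converges vaguely. For a measure $\nu$, let $\nu'(E)$ be the vertical limit at $E$ of its Poisson integral. This is a.e. the density of the a.c. part of $\nu$.

**Theorem 1.2.** *Consider (1.1J), or (1.1C) under (1.3).*

(a) *There is a set $\Sigma'$ of full measure in $\Sigma_{\rm ac}$ such that, whenever $L_j\to\infty$ and $\nu_{L_j}\to\nu$ vaguely,*
$$\lim_{j\to\infty}\frac{K_{L_j}(E)}{L_j}=\frac{\nu'(E)}{w(E)}\qquad\text{for all }E\in\Sigma'. \tag{1.4}$$

(b) *If the density of states does not exist, then $K_L(E)/L$ fails to converge for a.e. $E\in\Sigma_{\rm ac}$.*

(c) *For (1.1D), if the density of states $\nu$ exists, then for a.e. $E\in\Sigma_{\rm ac}$,*
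$$\lim_{L\to\infty}\frac1L\sum_{n=1}^L\|T_E(n)\|_{\rm HS}^2=2\bigl(1+|m(E+i0)|^2\bigr)\frac{\nu'(E)}{w(E)},$$
*where the norm is Hilbert–Schmidt. Otherwise the limit fails to exist for a.e. $E\in\Sigma_{\rm ac}$.*

Avila, Last, and Simon [2, (1.19)] put forward (1.4) as the behavior to hope for when the density of states exists. They proved it for almost every member of an ergodic family. Theorem 1.2 needs no ergodicity. In particular, it applies to every almost periodic potential.

Behind Theorem 1.2 is a formula that requires no assumption on the coefficients.

**Theorem 1.3.** *For any operator (1.1J) or (1.1C), and a.e. $E\in\Sigma_{\rm ac}$,*
$$\lim_{\delta\downarrow0}\ \limsup_{L\to\infty}\ \left|\frac{\log K_L(E+i\delta)}{2\pi\delta\,w(E)K_L(E)}-1\right|=0 .$$

Eichinger, Lukić, and Simanek [8] proved bulk universality a.e. on $\Sigma_{\rm ac}$ at the scale $1/K_L(E)$, and pointed out that the size of $K_L(E)$ is a separate question. Theorem 1.3 determines that size. We use their theorem for Theorems 1.2 and 1.3, but not for Theorem 1.1.

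In the Jacobi case, $1/K_L$ is the Christoffel function of $\rho$. Máté and Nevai [11] bounded it under a Szegő condition. Its a.e. asymptotics for regular measures are due to Máté, Nevai, and Totik [12], Totik [20], and Findley [9]. All of these results require $\log w$ to be integrable on an interval; see [3] for a recent account. If $w$ is only positive a.e. on an interval, convergence in mean was known [16, §14]. We remove the Szegő condition.

**Theorem 1.4.** (a) *Let $\rho$ have compact support $\mathfrak e$ of positive capacity, with equilibrium measure $\omega_{\mathfrak e}$. Suppose $\rho$ is regular, that is, $(a_1\cdots a_n)^{1/n}\to\operatorname{cap}\mathfrak e$. Then $K_L/L\to\omega_{\mathfrak e}'/w$ a.e. on $\{w>0\}$.*

(b) *Let $d\mu=w\,d\theta/2\pi+d\mu_{\rm s}$ be a probability measure on the unit circle with orthonormal polynomials $\varphi_n=\kappa_nz^n+\cdots$. If $\kappa_n^{1/n}\to1$, then for a.e. $\theta$,*
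$$n\Big/\sum_{j<n}|\varphi_j(e^{i\theta})|^2\to w(\theta).$$

The regularity hypotheses hold, for example, if the support is an interval or the circle and $w>0$ a.e. on it [18].

We turn to individual transfer matrices. The Schrödinger conjecture asserted that $\|T_E(n)\|$ is bounded for a.e. $E\in\Sigma_{\rm ac}$, and Avila [1] disproved it. The general upper bound from [10] is $n^{1/2}(\log n)^{1/2+\delta}$, and we know of no earlier improvement of the exponent $1/2$. The correct exponent is zero.

**Theorem 1.5.** *Let $h$ be given by (1.1D). For a.e. $E\in\Sigma_{\rm ac}$ and every $\varepsilon>0$,*
$$\|T_E(n,n')\|\le C_{E,\varepsilon}(1+|n-n'|)^{\varepsilon}\qquad\text{for all }n,n'\ge0 .$$

**Theorem 1.6.** *Let $\varepsilon_n\to0$. There is a potential with $V(n)\to0$ and $\Sigma_{\rm ac}=[-2,2]$, up to a null set, such that*
$$\limsup_{n\to\infty}n^{-\varepsilon_n}\|T_E(n)\|=\infty\qquad\text{whenever }0<|E|<2 .$$

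*Remarks.* 1. The closest earlier result to Theorem 1.5 that we know is Denisov's bound $\|\varphi_n\|_\infty\le Cn^{C\varepsilon}$ for weights on the circle with $1\le w\le1+\varepsilon$ [6].

2. The potential in Theorem 1.6 is not in $\ell^2$. We do not address the boundedness of solutions for $\ell^2$ potentials.

Section 2 contains the inequality for entire functions on which Theorems 1.1–1.4 rest. We prove Theorem 1.1 in Section 3, Theorems 1.2 and 1.3 in Section 4, and Theorem 1.4 in Section 5. Section 6 proves Theorem 1.5 by a different method. In Section 7 we prove Theorem 1.6, and we show that for Jacobi matrices the logarithm in [10] cannot be removed on the singular spectrum.

## §2. An Estimate for Entire Functions

**Theorem 2.1.** *Let $W\ge0$ be measurable on $[-r,r]$. For $\ell\ge1$, let $\mathcal F_\ell$ be the set of entire functions $f$ with*
$$\int_{-r}^r|f|^2W\,ds\le1,\qquad |f(z)|\le e^\ell\quad\text{for }|z|\le r+1 .$$
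*For a.e. $E$ with $W(E)>0$, there are a constant $C$ and a continuous function $G\ge0$ on $\mathbb C$ such that*
$$G(z)\le C|z-E|,\qquad\int_{\mathbb R}\frac{G(s)}{(s-E)^2}\,ds<\infty, \tag{2.1}$$
*and, for all $\ell\ge1$, $f\in\mathcal F_\ell$, and $|z|\le r+1$,*
$$|f(z)|^2\le C\ell\,e^{2\ell G(z)} . \tag{2.2}$$

The set $\{W>0\}$ need not contain an interval, and the Green's functions of its compact subsets can be very irregular. We use instead the potential of an equilibrium measure whose density is constrained to be bounded. Such measures were introduced by Rakhmanov [14] for polynomials of a discrete variable; see also [7].

**Lemma 2.2.** *Let $F\subset\mathbb R$ be compact, with $|F|>0$, and let $t>1/|F|$. There are a function $\sigma$, with $0\le\sigma\le t\chi_F$ and $\int\sigma=1$, and a constant $c_0$ such that*
$$g(z)=\int\log|z-s|\,\sigma(s)\,ds-c_0$$
*has the following properties:*

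(a) *$g$ is continuous and nonnegative on $\mathbb C$, and harmonic and positive off $F$.*

(b) $|\{x\in F\mid g(x)>0\}|\le1/t$.

(c) *$g(x+\zeta)+g(x-\zeta)-2g(x)\le2\pi t|\zeta|$ for $x\in\mathbb R$ and $\zeta\in\mathbb C$.*

*Proof.* The admissible $\sigma$ form a weakly compact subset of $L^2(F)$. The functional $\iint\log|x-s|\,\sigma(x)\sigma(s)\,dx\,ds$ is weakly continuous on this set, since its kernel is Hilbert–Schmidt. Let $\sigma$ be a maximizer. Its potential $U(z)=\int\log|z-s|\,\sigma(s)\,ds$ is continuous. Let $c_0$ be the essential infimum of $U$ on $\{\sigma>0\}$.

Then $g\ge0$ on the support of $\sigma\,ds$, and $g\to\infty$ at infinity. The minimum principle gives (a).

Suppose $U>c_0$ on a subset of $F\cap\{\sigma<t\}$ of positive measure. We could then move a little mass to this subset from a part of $\{\sigma>0\}$ where $U$ is smaller. That would increase the functional to first order. Hence $g=0$ a.e. on $F\cap\{\sigma<t\}$. Since $|\{\sigma=t\}|\le1/t$, this proves (b).

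The left side of (c) equals
$$\int\log\Bigl|1-\frac{\zeta^2}{(s-x)^2}\Bigr|\sigma(s)\,ds\le t\int_{\mathbb R}\log\Bigl(1+\frac{|\zeta|^2}{s^2}\Bigr)ds=2\pi t|\zeta| .\qquad\square$$

*Proof of Theorem 2.1.* Extend $W$ by zero. By the Lebesgue density theorem and Egorov's theorem, there is a compact $F\subset\{W>0\}$, omitting as little measure as we wish, and there are $c,\delta_0>0$, such that
$$\bigl|\{s\in(0,\delta)\mid W(x+s)\ge c,\ W(x-s)\ge c\}\bigr|\ge\delta/2\qquad(x\in F,\ 0<\delta\le\delta_0). \tag{2.3}$$
Take $t$ large and $g$ as in Lemma 2.2. Choose $A\ge1$ so that $G=Ag$ is at least $1$ on $|z|=r+1$.

Let $f\in\mathcal F_\ell$, and let $M$ be the maximum of $|f|e^{-\ell G}$ on $|z|\le r+1$. We claim that $M^2\le C\ell$, and we may assume $M>1$. The function $\log|f|-\ell G$ is subharmonic off $F$ and nonpositive on the boundary circle. So the maximum is attained at some $x_0\in F$. Put
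$$\Phi(\zeta)=f(x_0+\zeta)f(x_0-\zeta)/f(x_0)^2 .$$
Maximality and Lemma 2.2(c) give $|\Phi(\zeta)|\le e^{2\pi tA\ell|\zeta|}$ for $|\zeta|\le1$.

Let $b=\min(1,\delta_0,(2\pi tA)^{-1})$. Then $|\Phi|\le e$ on $|\zeta|\le b/\ell$, and $\Phi(0)=1$. By Schwarz's lemma, $|\Phi|\ge\frac12$ on $|\zeta|\le\delta$, where $\delta=b/(8\ell)$. Hence, for $0<s<\delta$,
$$|f(x_0)|^2\le2|f(x_0+s)f(x_0-s)|\le|f(x_0+s)|^2+|f(x_0-s)|^2 .$$
Integrating over the set in (2.3) gives $\frac12c\delta|f(x_0)|^2\le1$. Since $G\ge0$, we obtain $M^2\le16\ell/(bc)$. This is (2.2).

Now let $E\in F$ and $g(E)=0$. Lemma 2.2(a) and (c) give $g(z)\le2\pi t|z-E|$. A nonnegative harmonic function on $\mathbb C_+$ dominates the Poisson integral of its boundary values, so
$$\frac1\pi\int\frac{g(s)\,ds}{(s-E)^2+y^2}\le\frac{g(E+iy)}{y}\le2\pi t .$$
Letting $y\downarrow0$ proves (2.1). By Lemma 2.2(b), such points $E$ exhaust $\{W>0\}$, up to a null set, as $F$ and $t$ increase. $\square$

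## §3. Bounds on Cesàro Averages

We show that $N_L(E)$ has the same order of growth at almost all $E\in\Sigma_{\rm ac}$. A bound on its integral over $E$ then becomes a pointwise bound.

Throughout, $y=\operatorname{Im}z$. Define
$$[f,g]_n=-ia_n\bigl(f(n+1)\overline{g(n)}-f(n)\overline{g(n+1)}\bigr),\qquad[f,g]_x=i\bigl(f'(x)\overline{g(x)}-f(x)\overline{g'(x)}\bigr)$$
in the discrete and continuum cases, respectively. Each is a Hermitian form of signature $(1,1)$ in the Cauchy data. If $f$ and $g$ are solutions at energies $z$ and $\zeta$, Green's formula reads
$$[f,g]_L=[f,g]_0-i(z-\bar\zeta)\langle f,g\rangle_L, \tag{3.1}$$
with the inner product linear in $f$. Also, $[v+cu,v+cu]_0=-2\operatorname{Im}c$.

The Weyl solution satisfies $y\|\psi\|^2=\operatorname{Im}m$. Since $v=\psi-mu$, we have
$$K_L(z)\le N_L(z)\le C(1+K_L(z)) \tag{3.2}$$
locally uniformly in $\mathbb C_+$.

Put $\phi_z=(v_z-iu_z)/\sqrt2$ and $\Gamma_\zeta(z)=\log|[\phi_z,\phi_\zeta]_L|$.

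**Lemma 3.1.** *For $\zeta\in\overline{\mathbb C}_+$, the function $\Gamma_\zeta$ is harmonic on $\mathbb C_+$ and continuous up to $\mathbb R$. For $z\in\overline{\mathbb C}_+$,*
$$\tfrac12\log\bigl(1+yN_L(z)\bigr)\le\Gamma_\zeta(z)\le\log\Bigl(1+|z-\bar\zeta|\sqrt{N_L(z)N_L(\zeta)}\Bigr). \tag{3.3}$$

*Proof.* We have $[\phi_z,\phi_\zeta]_0=1$ and $\|\phi_z\|_L^2\le N_L(z)$. So the upper bound follows from (3.1).

Let $y>0$ and $x>0$. Then $[u,u]_x>0$, so $u(x)\ne0$. Put $c=-v(x)/u(x)$. The solution $v+cu$ vanishes at $x$, so (3.1) gives $\operatorname{Im}c\ge0$. Therefore
$$2|\phi_z(x)|^2=|u(x)|^2|c+i|^2\ge|u(x)|^2+|v(x)|^2 .$$
By (3.1), $[\phi_z,\phi_z]_L\ge1+yN_L(z)$, and this also holds for $y=0$.

In signature $(1,1)$, the Gram determinant of two vectors is nonpositive. Thus
$$|[\phi_z,\phi_\zeta]_L|^2\ge[\phi_z,\phi_z]_L\,[\phi_\zeta,\phi_\zeta]_L\ge1+yN_L(z).$$
This is the lower bound. It also shows that the entire function $z\mapsto[\phi_z,\phi_\zeta]_L$ has no zeros in $\overline{\mathbb C}_+$. $\square$

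Let $\ell=\ell(L)=\log(3+N_L(i))$. It tends to infinity, by the limit point assumption.

**Lemma 3.2.** *For each $r$ there is a constant $C_r$, independent of $L$, such that*

(a) *$\log N_L(z)\le C_r\ell$ for $|z|\le r$;*

(b) *$\ell\le C_r(1+N_L(E))$ for $-r\le E\le r$.*

*Proof.* (a) By (3.3), $\Gamma_i\ge0$ and $\Gamma_i(i)\le2\ell$. The Poisson inequality and Harnack's inequality give
$$\frac1\pi\int\frac{\Gamma_i(x+iy)}{1+x^2}\,dx\le\Gamma_i(i+iy)\le2(1+y)\ell .$$
Also, $\log N_L(z)\le2\Gamma_i(z)+\log(1/y)$ and $N_L(\bar z)=N_L(z)$. So the area integral of $\log^+N_L$ over $|z|\le r+1$ is $O(\ell)$. Since $\log N_L$ is subharmonic, (a) follows.

(b) By the Herglotz representation, $\Gamma_E(E+iy)/y$ is nonincreasing in $y$. By (3.3), its limit as $y\downarrow0$ is at most $N_L(E)$. Harnack's inequality now gives
$$\tfrac12\log(1+N_L(i))\le\Gamma_E(i)\le C_r\Gamma_E(E+i)\le C_rN_L(E).\qquad\square$$

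**Theorem 3.3.** *For any operator (1.1J) or (1.1C) and a.e. $E\in\Sigma_{\rm ac}$, there are $C$ and $G$ obeying (2.1) such that, for all $L$,*
$$N_L(s)\le C\ell\,e^{2\ell G(s)}\qquad(|s-E|\le1). \tag{3.4}$$
*In particular, $N_L(E)/\ell(L)$ is bounded above and away from zero for large $L$.*

*Proof.* Put $W=w/(1+|m|^2)$, using boundary values of $m$. The eigenfunction expansions in $u$ and in $v$ have the spectral measures of $m$ and $-1/m$. Their a.c. densities are $w$ and $w/|m|^2$, and both dominate $W$.

Let $\|c\|_L=1$. By Parseval's identity and Lemma 3.2(a), the entire functions $\langle u_z,c\rangle_L$ and $\langle v_z,c\rangle_L$ lie in the class $\mathcal F_{C\ell}$ on $[-r,r]$, with $C$ depending only on $r$. Apply Theorem 2.1, take the supremum over $c$, and let $r$ run through the integers. This proves (3.4). The last assertion follows from $G(E)=0$ and Lemma 3.2(b). $\square$

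*Proof of Theorem 1.1.* Assume $|\Sigma_{\rm ac}|>0$, and fix $r$ with $\int_{-r}^rW>0$. The eigenfunction estimates of Last and Simon give
$$\int_{-r}^rN_L(E)W(E)\,dE\le CL\qquad(L\ge1).$$
For (1.1J), this is the normalization of the orthonormal polynomials. For (1.1C) under (1.3), it is [10, Theorem 2.1C and the second remark after it]. Integrating Lemma 3.2(b) against $W$ yields
$$\ell(L)\le CL. \tag{3.5}$$
By Theorem 3.3, $N_L(E)=O(L)$ for a.e. $E\in\Sigma_{\rm ac}$. For (1.1D) this finishes the proof, because
$$\sum_{n=1}^L\|T_E(n)\|_{\rm HS}^2=N_L(E)+N_{L+1}(E)-1 . \tag{3.6}$$

In the continuum we must also bound derivatives. Let $f$ be $u_E$ or $v_E$. Let $\chi$ equal $1$ on $[0,L]$, vanish beyond $L+1$, and be linear in between. Since $f(0)f'(0)=0$,
$$\int|(\chi f)'|^2+\int(V-E)(\chi f)^2=\int(\chi')^2f^2 .$$
By (1.3), $\int\max(-V,0)\,g^2\le\frac12\int(g')^2+C\int g^2$ for real $g\in H^1(0,\infty)$. Hence $\|f'\|_L^2\le C_E\|f\|_{L+1}^2$. $\square$

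## §4. Limits and the Density of States

We need the following part of the matrix universality theorem of [8]. It is obtained from the trace and the $(1,1)$ entry in Theorems 1.5 and 1.8 of the arXiv version.

**Theorem 4.1 ([8]).** *Consider (1.1J) or (1.1C). Suppose $m(E+iy)\to\eta\in\mathbb C_+$ as $y\downarrow0$, and put $k_L=(\operatorname{Im}\eta)K_L(E)$. Then for each $R>0$, as $L\to\infty$,*
$$\frac{N_L(E)}{K_L(E)}\to1+|\eta|^2,\qquad\frac{N_L(E+iR/k_L)}{N_L(E)}\to\frac{\sinh2R}{2R}. \tag{4.1}$$

This describes the growth at distance $R/k_L$ from the real axis. The estimate (3.4) lets us carry the description to a fixed distance $\delta$.

*Proof of Theorem 1.3.* Let $\Sigma'$ be the set of $E\in\Sigma_{\rm ac}$ to which Theorems 3.3 and 4.1 both apply. Fix $E\in\Sigma'$. Write $\Gamma=\Gamma_E$ and $k=k_L=\pi w(E)K_L(E)$. The quantities $k$, $N_L(E)$, and $\ell$ are comparable.

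Fix $R\ge2$ and $0<\delta<1$, and set $y=R/k$. Below, $L$ is large depending on $R$ and $\delta$, while $C$ depends on none of the three. By (3.3) and (4.1), $|\Gamma(E+iy)-R|\le C\log R$. That is,
$$\Bigl|\frac{\Gamma(E+iy)}y-k\Bigr|\le Ck\,\frac{\log R}R . \tag{4.2}$$
By (3.2) and (3.3), for fixed $\delta$,
$$\Gamma(E+i\delta)=\tfrac12\log K_L(E+i\delta)+O(\log k). \tag{4.3}$$
The Herglotz representation of $\Gamma$ gives
$$0\le\frac{\Gamma(E+iy)}y-\frac{\Gamma(E+i\delta)}\delta=\frac1\pi\int\frac{(\delta^2-y^2)\,\Gamma(E+s)}{(s^2+y^2)(s^2+\delta^2)}\,ds . \tag{4.4}$$

The region $|s|>1$ contributes at most $2\delta^2\Gamma(E+i)\le2\delta^2N_L(E)\le C\delta^2k$. For $|s|\le1$, (3.3) and (3.4) give
$$\Gamma(E+s)\le\log(1+Ck|s|)+Ck\,G(E+s).$$
The logarithmic term contributes at most
$$\frac1{\pi y}\int\frac{\log(1+CR|t|)}{1+t^2}\,dt\le Ck\,\frac{\log R}R .$$
Combine (4.2)–(4.4), divide by $k$, let $L\to\infty$, and then let $R\to\infty$. The result is
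$$\limsup_{L\to\infty}\Bigl|\frac{\log K_L(E+i\delta)}{2\delta k_L}-1\Bigr|\le C\delta^2+C\int_{-1}^1\frac{G(E+s)}{s^2}\,\frac{\delta^2}{s^2+\delta^2}\,ds .$$
By (2.1) and dominated convergence, the right side tends to zero with $\delta$. $\square$

*Proof of Theorem 1.2.* We may assume $|\Sigma_{\rm ac}|>0$. In the discrete case, put $P_L(z)=u_z(L+1)$ and $M_L=-a_Lu(L)/u(L+1)$. In the continuum, put $P_L(z)=u_z(L)$ and $M_L=-u'(L)/u(L)$. By (3.1),
$$yK_L(z)=|P_L(z)|^2\operatorname{Im}M_L(z).$$
Harnack's inequality for $\operatorname{Im}M_L$ shows that the harmonic function
$$\gamma_L(z)=\frac1L\log|P_L(z)|+\frac1{2L}\log\operatorname{Im}M_L(i)$$
equals $(2L)^{-1}\log K_L(z)+O(1/L)$, locally uniformly in $\mathbb C_+$. By Lemma 3.2(a), (3.5), and $K_L\ge K_1>0$, the $\gamma_L$ are locally bounded, and their limits as $L\to\infty$ are nonnegative.

Since $P_L$ is a polynomial or an entire function of order $\frac12$,
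$$S_L(z):=\int\frac{d\nu_L(s)}{s-z}=-\frac{P_L'(z)}{LP_L(z)}=-\partial_x\gamma_L+i\,\partial_y\gamma_L .$$
So if $\gamma_L\to\gamma$ along a sequence, then $S_L\to S=-\partial_x\gamma+i\partial_y\gamma$. Moreover, $\nu_L$ then converges vaguely to the measure $\nu$ in the Herglotz representation of $S$.

Fix such a sequence and $E\in\Sigma'$. Let $\lambda$ be a limit point along it of the bounded quantities $\pi w(E)K_L(E)/L$. By Theorem 1.3, $\gamma(E+i\delta)/\delta\to\lambda$ as $\delta\downarrow0$. Write
$$\gamma(z)=\beta y+\int\frac{y\,d\tau(s)}{|s-z|^2},\qquad\text{so that}\qquad S(z)=i\Bigl(\beta+\int\frac{d\tau(s)}{(s-z)^2}\Bigr).$$
Monotone convergence gives $\beta+\int(s-E)^{-2}d\tau=\lambda$. Dominated convergence then gives
$$S(E+i0)=i\lambda. \tag{4.5}$$
In particular, $\lambda=\pi\nu'(E)$. Every subsequence of $L_j$ has a further subsequence of the kind considered, so (a) follows.

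Suppose $K_L(E)/L$ converges on a subset of $\Sigma'$ of positive measure. By (4.5), all limits $S$ have the same boundary values on this subset. By the boundary uniqueness theorem for Herglotz functions, they coincide. Hence $\nu_L$ converges, which proves (b).

Since $N_L$ increases with $L$, (3.6) shows that the averages in (c) converge exactly when $2N_L(E)/L$ does, and to the same limit. So (c) follows from (a), (b), and (4.1). $\square$

*Example.* Let $V(n)=\cos(\log n)$. By Stolz's theorem on slowly oscillating potentials [19], $(-1,1)\subset\Sigma_{\rm ac}$. The first moment of $\nu_L$ is
$$L^{-1}\sum_{n\le L}V(n)=\operatorname{Re}\bigl(L^i/(1+i)\bigr)+o(1),$$
which has no limit. So alternative (b) does occur.

*Remark.* By [8], consecutive eigenvalues of the truncation of (1.1J) near a.e. $E\in\Sigma_{\rm ac}$ have spacing asymptotic to $1/(w(E)K_L(E))$. If the density of states exists and $\nu'(E)>0$, the spacing is therefore asymptotic to $1/(L\nu'(E))$. This is the strong clock behavior of [2].

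## §5. Christoffel Functions

*Proof of Theorem 1.4.* For a regular measure, $\nu_L\to\omega_{\mathfrak e}$ [18]. So (a) is a case of Theorem 1.2.

For (b), put $k_n(\theta)=\sum_{j<n}|\varphi_j(e^{i\theta})|^2$. This is the maximum of $|P(e^{i\theta})|^2$ over polynomials of degree less than $n$ with unit norm in $L^2(\mu)$. Testing with a Dirichlet kernel and using the Fejér–Lebesgue theorem gives $\limsup n/k_n\le w$ a.e., as in [12]. It remains to prove that $\limsup k_n/n\le1/w$ a.e. on $\{w>0\}$.

The Verblunsky coefficients satisfy $\sum_{j<n}|\alpha_j|^2\le2\log\kappa_n=o(n)$. The Szegő recursion gives $|\varphi_n|\le\kappa_n\prod_{j<n}(1+|\alpha_j|)$ on the circle. Hence $k_n\le e^{2n\varepsilon_n}$ with $\varepsilon_n\to0$. For $P$ as above, the entire function $f(z)=e^{-i(n-1)z/2}P(e^{iz})$ therefore obeys
$$|f(z)|\le e^{n\varepsilon_n+n|y|/2}.$$

Apply Theorem 2.1 with $r=\pi$, $W=w/2\pi$, and $\ell$ a fixed multiple of $n$. For a.e. $E\in(-\pi,\pi)$ with $w(E)>0$, we get $C\ge1$ and $G$ obeying (2.1) with
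$$|f(z)|^2\le Cne^{2nG(z)}\qquad(|z-E|\le1).$$
We may assume that $E$ is a Lebesgue point of $w$. Let $f_n$ come from the extremal polynomial at $E$, and put $F_n(\zeta)=n^{-1/2}f_n(E+\zeta/n)$. By (2.1), the $F_n$ form a normal family.

Define $b_n(s)=\min(G(s),\varepsilon_n)$ for $|s-E|\le1$, and $b_n(s)=\varepsilon_n$ for other real $s$. Then $|f_n|^2\le Cne^{2nb_n}$ on $\mathbb R$. The Poisson inequality in each half-plane gives, for nonreal $\zeta$,
$$\log|F_n(\zeta)|\le\tfrac12\log C+\tfrac12|\operatorname{Im}\zeta|+\frac{|\zeta|^2}{\pi|\operatorname{Im}\zeta|}\int\frac{b_n(s)}{(s-E)^2}\,ds .$$
The integral tends to zero by dominated convergence. So any limit $F$ of the $F_n$ has exponential type at most $\frac12$.

The normalization of $f_n$ and the Lebesgue point condition give $\frac{w(E)}{2\pi}\int_{\mathbb R}|F|^2\le1$. By the Paley–Wiener theorem,
$$|F(0)|^2\le\frac1{2\pi}\int_{\mathbb R}|F|^2\le\frac1{w(E)}.$$
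Since $|F_n(0)|^2=k_n(E)/n$, the proof is complete. $\square$

## §6. Pointwise Bounds on Transfer Matrices

To prove Theorem 1.5, we attach to $h$ a left half-line whose Weyl function is constant. The constant is chosen so that the resulting Green's function is nearly purely imaginary at most real energies near $E$, at all sites at once. The argument is inspired by the work of Breimesser–Pearson [4] and Remling [15] on reflectionless limits, and by the use of the exponential Herglotz representation in [13].

Fix $E$ such that $\eta=m(E+i0)\in\mathbb C_+$ and $s\mapsto m(s+i0)$ is approximately continuous at $E$. Almost every $E\in\Sigma_{\rm ac}$ qualifies. Put $\chi=v+\bar\eta u$, and let
$$X_n=\binom{\chi(n+1)}{\chi(n)},\qquad\Psi_n=\binom{\psi(n+1)}{\psi(n)},\qquad Q_n(z)=\frac{X_n\Psi_n^t+\Psi_nX_n^t}{2(\bar\eta-m(z))}.$$
The Wronskian $\det(\Psi_n,X_n)$ equals $\bar\eta-m(z)$. So $Q_n$ is a symmetric matrix with
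$$\det Q_n=-\tfrac14,\qquad Q_n=T_z(n,n')\,Q_{n'}\,T_z(n,n')^t . \tag{6.1}$$

**Lemma 6.1.** *For each $\varepsilon>0$ there are $c,C,y_0>0$ such that, for all $n\ge1$ and $0<y\le y_0$,*
$$\|Q_n(E+iy)\|\le Cy^{-\varepsilon},\qquad\operatorname{Im}Q_n(E+iy)\ge cy^{\varepsilon}I .$$

*Proof.* For $0\ne a\in\mathbb R^2$, put $q(z)=a^tQ_n(z)a$. Choose $b\in\mathbb R^2$ so that the matrix with rows $b,a$ has determinant one. Then
$$\frac1q=\frac{b\cdot\Psi_n}{a\cdot\Psi_n}-\frac{b\cdot X_n}{a\cdot X_n}.$$
By (3.1),
$$\operatorname{Im}\Bigl(-\frac1q\Bigr)=\frac{\operatorname{Im}\eta+y\|\chi\|_n^2}{|a\cdot X_n|^2}+\frac{y\sum_{j>n}|\psi(j)|^2}{|a\cdot\Psi_n|^2}. \tag{6.2}$$
Thus $q$ is a Herglotz function. If $a$ is a coordinate vector, (6.2) also shows that $|q(E+i)|\le1$.

For real $s$, put $\Delta(s)=|m(s+i0)-\eta|/\operatorname{Im}\eta$. At such an energy, $\psi=\bar\chi+(m-\eta)u$ and $u=-\operatorname{Im}\chi/\operatorname{Im}\eta$. Consequently,
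$$q(s+i0)=\frac{i\,|a\cdot X_n|^2}{2\operatorname{Im}\eta}\cdot\frac{1+e_1}{1+e_2},\qquad|e_1|,|e_2|\le\Delta(s).$$
Since $0\le\arg q\le\pi$, the bounded harmonic function $\vartheta=\arg q-\pi/2$ satisfies $|\vartheta(s)|\le\pi\min(1,\Delta(s))$ a.e. on $\mathbb R$. Define
$$\omega(y)=\int\frac{y\min(1,\Delta(s))}{(s-E)^2+y^2}\,ds .$$
This does not depend on $n$ or $a$. By approximate continuity, $\omega(y)\to0$ as $y\downarrow0$.

The Poisson formula and the identity $q'(z)/q(z)=\pi^{-1}\int\vartheta(s)(s-z)^{-2}ds$ give
$$|\vartheta(E+iy)|\le\omega(y),\qquad|q(E+iy)|\le|q(E+i)|\exp\int_y^1\frac{\omega(t)}t\,dt .$$
So the diagonal entries of $Q_n(E+iy)$ are $O(y^{-\varepsilon})$, uniformly in $n$. By (6.1), so is the off-diagonal entry.

Choose $y_0\le1$ with $\omega\le\pi/4$ on $(0,y_0]$. Write $Q_n=A+iB$ with $A,B$ real and symmetric. The bound on $\vartheta$ holds for every $a$, so $-B\le A\le B$. Therefore
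$$\tfrac14=\det B\,\bigl|\det(i+B^{-1/2}AB^{-1/2})\bigr|\le2\det B .$$
The smaller eigenvalue of $B$ is thus at least $1/(8\|B\|)$. $\square$

*Proof of Theorem 1.5.* One step changes only the constant, so it suffices to treat sites $n,n'\ge1$. Fix $0<\varepsilon\le\frac18$ and an interval $J$ of $d$ positive integers. Let $\tau=\max_{n,n'\in J}\|T_E(n,n')\|$. Put $z=E+iy$ with $y=c_1(d\tau^2)^{-2}$, where $c_1\le y_0$ is small and independent of $J$.

For $n'\le n$ in $J$, variation of parameters gives $T_z(n,n')=T_E(n,n')M$ with
$$\|M-I\|\le e^{yd\tau^2}-1\le2y^{1/2}.$$
By Lemma 6.1, $\|MQ_{n'}M^t-Q_{n'}\|\le Cy^{1/2-\varepsilon}$. So $\operatorname{Im}(MQ_{n'}M^t)\ge\frac c2y^\varepsilon I$ if $c_1$ is small enough. Since $T_E$ is real, (6.1) yields
$$\tfrac c2\,y^\varepsilon\,\|T_E(n,n')\|^2\le\|Q_n\|\le Cy^{-\varepsilon}.$$
Maximizing over $n,n'$ gives $\tau^2\le C(d\tau^2)^{4\varepsilon}$, and hence $\tau\le Cd^{4\varepsilon}$. As $\varepsilon$ is arbitrarily small, the theorem follows. $\square$

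## §7. Optimality of the Bounds

The potential in Theorem 1.6 is made of two-sided bumps of Wigner–von Neumann type [21]. At the resonant energy, one half of a bump produces power growth and the other half undoes it. We repeat the bump while slowly changing its frequency. The use of slow deformations of periodic potentials to preserve a.c. spectrum comes from Avila [1].

Let $E=2\cos k$ with $0<k<\pi/2$, and put
$$\Omega=\begin{pmatrix}e^{ik}&e^{-ik}\\1&1\end{pmatrix},\qquad D=\begin{pmatrix}e^{ik}&0\\0&e^{-ik}\end{pmatrix},\qquad\|T\|_k=\|\Omega^{-1}T\Omega\| .$$
Write a solution as $(f(n+1),f(n))^t=\Omega D^nc_n$. Then $c_n=(I+Y_n)c_{n-1}$, where
$$Y_n=\frac{iV(n)}{2\sin k}\begin{pmatrix}1&e^{-2ikn}\\-e^{2ikn}&-1\end{pmatrix},\qquad I+Y_n\in SU(1,1).$$

Fix $0<\beta\le\frac14$ and let $I_\beta=[\beta,\frac\pi2-\beta]$. For $q=4^p$ and $\kappa\in I_\beta$, define a bump on $-q\le n\le q$ by
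$$V_\kappa(n)=\pm\frac{4\delta\sin(2\kappa n)}n\quad\text{if }|n|>\sqrt q,\qquad V_\kappa(n)=0\quad\text{otherwise}.$$
Let $M(\kappa)=(I+Y_q)\cdots(I+Y_{-q})$. The next two lemmas hold for either choice of sign. Their constants depend only on $\beta$.

**Lemma 7.1.** *Let $\delta>0$ be small enough, depending on $\beta$, and let $k,\kappa\in I_\beta$.*

(a) *$\|M(\kappa)-I\|\le C\delta$.*

(b) *If $|k-\kappa|\le q^{-2}$ and $q$ is large, then $\|(I+Y_q)\cdots(I+Y_1)\|\ge\frac12q^{\delta/2}$.*

*Proof.* Put $b=\pm\delta/\sin k$ and $\alpha=k-\kappa$. For $|n|>\sqrt q$,
$$Y_n=\frac bn\begin{pmatrix}0&e^{-2i\alpha n}\\e^{2i\alpha n}&0\end{pmatrix}+Z_n .$$
The entries of $nZ_n/b$ are fixed linear combinations of $e^{\pm2i\kappa n}$ and $e^{\pm2i(k+\kappa)n}$. These frequencies stay away from $2\pi\mathbb Z$. So any sum of $Z_n$ over an interval in $|n|>2^j$ is $O(\delta2^{-j})$.

We use the following comparison, which results from telescoping and summation by parts. Suppose $\sum(\|Y_n\|+\|Y_n'\|)\le1$, and all partial sums of $Y_n-Y_n'$ have norm at most $\epsilon$. Then $\prod(I+Y_n)$ and $\prod(I+Y_n')$ differ by $O(\epsilon)$.

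For $p\le j<2p$, let $R_j^\pm$ be the ordered product of the $I+Y_n$ over $2^j<\pm n\le2^{j+1}$. Put $\theta_j=2^j|\alpha|$ and $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Comparing first with $Y_n'=b\sigma_1/n$ and then with $Y_n'=0$ gives
$$R_j^\pm=2^{\pm b\sigma_1}+O\bigl(\delta(\theta_j+2^{-p})\bigr),\qquad R_j^\pm=I+O\bigl(\delta\min(1,\theta_j^{-1})\bigr). \tag{7.1}$$
Hence
$$\|R_j^+R_j^--I\|\le C\delta\bigl(\min(\theta_j,\theta_j^{-1})+2^{-p}\bigr).$$
Now
$$M-I=\sum_jR^+_{2p-1}\cdots R^+_{j+1}\,(R_j^+R_j^--I)\,R^-_{j+1}\cdots R^-_{2p-1}.$$
The number of $l>j$ with $\theta_l<1$ is at most $\min(p,\log_2^+\theta_j^{-1})$. So for small $\delta$, (7.1) gives
$$\prod_{l>j}\|R_l^+\|\,\|R_l^-\|\le2\min\bigl(2^{p/2},\max(1,\theta_j^{-1/2})\bigr).$$
Therefore
$$\|M-I\|\le C\delta\Bigl(\sum_j\min(\theta_j^{1/2},\theta_j^{-1})+p2^{-p/2}\Bigr)\le C\delta .$$

Under the hypothesis of (b), $\theta_j\le2^{-p}$. By (7.1),
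$$R^+_{2p-1}\cdots R^+_p=2^{pb\sigma_1}+O(p2^{-p/2}).$$
The main term has norm $q^{|b|/2}\ge q^{\delta/2}$. $\square$

Put $\epsilon=q^{-5}$. Form a *stage* by placing the bumps $V_\kappa$ side by side, as $\kappa$ runs through $\beta,\beta+\epsilon,\beta+2\epsilon,\dots$ in $I_\beta$. Its length is at most $6q^6$.

**Lemma 7.2.** *Let $\delta$ be small and $q$ large, both depending on $\beta$. If $k\in I_\beta$ and $|\sin((2q+1)k)|\ge\beta$, then the transfer matrix $T$ across the stage satisfies $\|T\|_k\le e^{7\beta}$.*

*Proof.* After conjugation by $\Omega$, the transfer matrix across one bump is $A(\kappa)=D^qM(\kappa)D^{q+1}$. By Lemma 7.1, it is within $C\delta$ of $D^{2q+1}$. The latter acts on the unit disk as a rotation whose multiplier is at distance at least $2\beta$ from $1$.

For small $\delta$, therefore, $A(\kappa)$ has a fixed point $\zeta(\kappa)$ with $|\zeta|\le\beta$, and a multiplier $\lambda(\kappa)$ there with $|\lambda-1|\ge\beta$. Both are smooth functions of the matrix, with bounds depending only on $\beta$.

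We have $\prod(1+\|Y_n\|)\le q$ for small $\delta$, and $\sum_n\|\partial_\kappa^rY_n\|=O(q^r)$ for $r=1,2$. So $A'=O(q^2)$ and $A''=O(q^3)$. It follows that $\zeta',\lambda'=O(q^2)$ and $\zeta''=O(q^4)$. Put
$$z(\kappa)=\zeta(\kappa)+\epsilon\,\frac{\zeta'(\kappa)}{\lambda(\kappa)-1}.$$
Then $|z|\le2\beta$ for large $q$. By Taylor's formula,
$$A(\kappa)\cdot z(\kappa)=\zeta+\epsilon\,\frac{\lambda\zeta'}{\lambda-1}+O(\epsilon^2q^4)=z(\kappa+\epsilon)+O(\epsilon^2q^4).$$

Each $A(\kappa)$ is an isometry of the hyperbolic metric, so these errors add. Their total is $O(\epsilon q^4)=O(1/q)$. Points of modulus at most $2\beta$ are within hyperbolic distance $6\beta$ of $0$. So for large $q$, the product $\Pi$ of the $A(\kappa)$ moves $0$ by at most $13\beta$. Finally, $\|\Pi\|=\exp(\frac12\operatorname{dist}(0,\Pi\cdot0))$. $\square$

*Proof of Theorem 1.6.* Let $\beta_j=2^{-j-1}$, and choose $\delta_j\le\beta_j$ as in the two lemmas. Build $V$ by concatenating stages with parameters $\beta_j,\delta_j,q_j$. Let $n_j$ be the last site of stage $j$. Since $\delta_j$ does not depend on $q_j$, we can take $q_j$ so large that both lemmas apply and
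$$n_j\le q_j^7,\qquad q_j^{\delta_j/8}\ge j,\qquad\varepsilon_n\le\delta_j/56\ \text{ for }n\ge q_j .$$
Clearly $V\to0$, so $\Sigma_{\rm ac}\subset[-2,2]$ up to a null set. Replacing $(E,V)$ by $(-E,-V)$ preserves the norms of transfer matrices, and the lemmas hold for both signs. So it suffices to estimate these norms for $0<E<2$.

The set of $k\in(0,\pi/2)$ excluded by Lemma 7.2 at stage $j$ has measure $O(\beta_j)$. By Borel–Cantelli and $\sum\beta_j<\infty$,
$$B(E):=\sup_j\|T_E(n_j)\|<\infty\qquad\text{for a.e. }E\in(-2,2).$$
Carmona's formula [5], in its discrete form [17], says that the measures
$$\frac{dE}{\pi\bigl(u_E(n)^2+u_E(n+1)^2\bigr)}$$
converge weakly to $\rho$. Taking $n=n_j$ shows that $d\rho\ge\pi^{-1}B(E)^{-2}dE$. So $\Sigma_{\rm ac}=[-2,2]$ up to a null set.

Now fix any $k\in(0,\pi/2)$. For large $j$, stage $j$ contains a bump with $|k-\kappa|\le q_j^{-5}$. By Lemma 7.1(b), there are $q_j\le n'<n''\le n_j$ with $\|T_E(n'',n')\|_k\ge\frac12q_j^{\delta_j/2}$. So $\|T_E(n)\|_k\ge\frac12q_j^{\delta_j/4}$ for $n=n'$ or $n=n''$. For this $n$ we have $n^{\varepsilon_n}\le q_j^{\delta_j/8}$, and therefore $n^{-\varepsilon_n}\|T_E(n)\|_k\ge j/2$. $\square$

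Our last result concerns the singular spectrum. The remarks after [10, Theorem 3.10] give $K_L(E)=O(Lf(L))$ for $\rho$-a.e. $E$, singular part included, whenever $f$ is increasing and $\sum1/f(2^j)<\infty$. That argument applies equally to Jacobi matrices. We have shown that $f=1$ suffices on the a.c. part. On the singular part, the summability condition cannot be weakened. Our example is a Jacobi matrix; we do not construct one with $a_n\equiv1$.

**Theorem 7.3.** *Let $f\ge1$ be nondecreasing, with $\sum1/f(2^j)=\infty$. There is a bounded Jacobi matrix such that*
$$\limsup_{L\to\infty}\frac{K_L(E)}{Lf(L)}>0\qquad\text{for }\rho\text{-a.e. }E .$$

*Proof.* Put $\theta_j=1/(2f(2^{j+2}))$ and $B_j=\{t\in[0,1)\mid 2^jt\bmod1<\theta_j\}$. For $i<j$,
$$|B_i\cap B_j|\le\theta_i\theta_j+2^{i-j}\theta_j .$$
So the variance of $\sum_{j\le n}\chi_{B_j}$ is at most three times its mean, and the mean diverges. By Chebyshev's inequality, a.e. $t$ lies in infinitely many $B_j$.

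The endpoints of the components of $B_1,\dots,B_j$ cut $[0,1)$ into a partition $\mathcal P_j$ with at most $2^{j+2}$ intervals. Choose step functions $x_j$ that are constant on these intervals and take distinct values on distinct intervals. For $J\in\mathcal P_j$, let $l_J$ be the Lagrange polynomial with $l_J\circ x_j=\chi_J$. Its degree is less than $2^{j+2}$.

Choosing each $x_{j+1}$ close enough to $x_j$, we can make the $x_j$ converge uniformly to a bounded function $x$ with
$$|l_J\circ x-\chi_J|\le\tfrac14|J|^{1/2}\qquad\text{for all }j\text{ and all }J\in\mathcal P_j .$$
Let $\rho$ be the image of Lebesgue measure under $x$. Its support is compact and infinite, so it is the spectral measure of a bounded Jacobi matrix.

If $t\in B_j$, then $t$ lies in some $J\in\mathcal P_j$ with $|J|\le\theta_j2^{-j}$. With $L=2^{j+2}$, the extremal property of $K_L$ gives
$$K_L(x(t))\ge\frac{|l_J(x(t))|^2}{\int|l_J|^2\,d\rho}\ge\frac{9}{25|J|}\ge\frac{Lf(L)}6 .\qquad\square$$
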